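\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CT}{T_{\C}}
\newcommand{\cO}{\mathcal O}
\newcommand{\Levi}{\mathcal L}
\newcommand{\ob}{\mathfrak o}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Complex tangencies and Stein tubular neighbourhoods]{Complex tangencies and Stein tubular\protect\\ neighbourhoods in all dimensions}
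\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex manifold of dimension $n\ge3$. We prove that every closed smooth submanifold of $X$ of real dimension at most $n$ can be moved, by a $\mathcal C^0$-small smooth isotopy, to a submanifold with a basis of strongly pseudoconvex Stein tubular neighbourhoods. The isotopy reduces all CR singularities to products of the surfaces $w=\bar z^{\,d}$ with a totally real factor. We also show that the complex tangencies of an $n$-dimensional submanifold can all be made hyperbolic if and only if a single identity holds in $K$-theory. When the identity fails, generic submanifolds in the isotopy class have no Stein neighbourhood basis.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}

Let $M$ be a closed smooth $m$-manifold, $X$ a complex manifold of dimension $n\ge m$, and $f:M\hookrightarrow X$ a smooth embedding. We write
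$H_p=df_p(T_pM)\cap i\,df_p(T_pM)$
for the complex tangent space at $p\in M$. The point $p$ is \emph{totally real} if $H_p=0$, and \emph{CR-singular of order $k$} if $\dim_\C H_p=k>0$. When $m=n$ and $p$ has order one, there are holomorphic coordinates $(x+iy,z,w)\in\C^{n-2}\times\C\times\C$ centred at $f(p)$ in which $f(M)$ is a graph
\begin{equation}\label{eq:bishop}
 y=O(2),\qquad w=az^2+bz\bar z+c\bar z^2+O\bigl(|x|^2+|x||z|\bigr)+O(3).
\end{equation}
Following Bishop \cite{Bishop}, such a point is called \emph{elliptic} if $|b|>2|c|$ and \emph{hyperbolic} if $|b|<2|c|$.

The function theory near $f(M)$ depends on these singularities. A totally real submanifold has a basis of Stein tubular neighbourhoods, namely the sublevel sets of the squared distance. A single elliptic point rules out a Stein neighbourhood basis, because every Stein neighbourhood contains a fixed family of attached analytic discs \cite{Bishop,KW}. In general, characteristic classes prevent the removal of CR singularities. One is therefore led to ask how far they can be simplified by an isotopy, and which isotopy classes contain a submanifold with a basis of Stein tubular neighbourhoods.

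For $m=n=2$ these questions are well understood. Using the cancellation theorem of Eliashberg and Harlamov \cite{EH}, Forstneri\v c \cite{F92,F03} showed that a surface with nonpositive Lai indices is isotopic to one with only hyperbolic points and a basis of Stein tubular neighbourhoods; see also \cite{Slapar}. The adjunction inequality shows that such a hypothesis is needed. For example, no smooth two-sphere in $\C^2$ has a Stein tubular neighbourhood \cite{Nemirovski}. The obstruction disappears if nonsmooth embeddings are allowed \cite{Gompf}.

For $n\ge3$, Eliashberg's handle construction \cite{Eliashberg,CE} deforms a tubular neighbourhood of $f(M)$ into a Stein domain, but it does not give Stein domains shrinking to one smooth submanifold. For $m<n$, polynomially convex perturbations in $\C^n$ were obtained when $n\ge\lfloor5m/4\rfloor$ in \cite{GS} and when $m\le11$ in \cite{ASW}; polynomial convexity gives Stein neighbourhoods without control of their topology. For $m=n$, Webster \cite{Webster} related complex tangencies to the Euler and Pontryagin numbers and asked whether $S^4$ embeds in $\C^4$ without elliptic points. Slapar and Strle proved a cancellation theorem in dimension three \cite{SS3}, and they answered Webster's question by constructing a four-sphere in $\C^4$ with only hyperbolic points and a basis of Stein tubular neighbourhoods \cite{SS}.

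In this paper, we show that for $n\ge3$ every isotopy class contains a submanifold with such a basis.

\begin{theorem}\label{thm:stein}
Let $X$ be a complex manifold of dimension $n\ge3$ and $M$ a closed smooth manifold of dimension $m\le n$. Every smooth embedding $f_0:M\hookrightarrow X$ admits an arbitrarily $\mathcal C^0$-small smooth isotopy to an embedding $f$ whose image has a basis of smoothly bounded, strongly pseudoconvex Stein tubular neighbourhoods $\Omega_\varepsilon$. Moreover, $f(M)$ is locally polynomially convex and $\cO(\Omega_\varepsilon)$-convex, and every continuous function on $f(M)$ is a uniform limit of functions in $\cO(\Omega_\varepsilon)$.
\end{theorem}

The range of dimensions is optimal. A Stein $n$-manifold has no homology above degree $n$ \cite{AF}, so $m\le n$ is necessary. Since curves are totally real, $m=n=2$ is the only case with $m\le n$ in which the conclusion fails.

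Theorem~\ref{thm:stein} rests on a reduction of all CR singularities to a finite list of models. For $0\le 2k\le m$ and integers $d_1,\dots,d_k\ge2$, consider the submanifold of $\C^{m-2k}\times\C^k\times\C^k\times\C^{n-m}$ given in the coordinates $(\zeta,z,w,t)$ by
\begin{equation}\label{eq:model}
 \Imag\zeta=0,\qquad w_1=\bar z_1^{\,d_1},\ \dots,\ w_k=\bar z_k^{\,d_k},\qquad t=0.
\end{equation}
We call an embedding $f$ \emph{monomial} if every point of $f(M)$ is the centre of smooth complex-valued coordinates $(\zeta,z,w,t)$ on $X$, with $\bar\partial(\zeta,z,w,t)$ vanishing to infinite order along $f(M)$, in which $f(M)$ has the form \eqref{eq:model}.

\begin{theorem}\label{thm:main}
Under the hypotheses of Theorem~\ref{thm:stein}, $f_0$ admits an arbitrarily $\mathcal C^0$-small smooth isotopy to a monomial embedding whose exponents satisfy $d_j\le\lfloor m/2\rfloor+1$.
\end{theorem}

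For $m=n$, the model with $k=1$ and $d_1=2$ is hyperbolic, while the other singular models are not generic. The next theorem determines when the hyperbolic model suffices. This answers Webster's question for arbitrary $M$ and $X$.

\begin{theorem}\label{thm:hyperbolic}
Let $f_0:M\hookrightarrow X$ be a smooth embedding of a closed $n$-manifold into a complex $n$-manifold, $n\ge3$, and put $\Lambda=\det(f_0^*TX)\otimes\det(TM\otimes\C)^{-1}$. The following are equivalent.
\begin{enumerate}
\item[(a)] $[f_0^*TX]-[TM\otimes\C]=[\Lambda^2]-[\Lambda]$ in the complex $K$-group $K(M)$.
\item[(b)] There is an arbitrarily $\mathcal C^0$-small smooth isotopy from $f_0$ to an embedding all of whose CR-singular points are hyperbolic.
\item[(c)] $f_0$ is homotopic to an immersion all of whose CR-singular points are hyperbolic.
\end{enumerate}
If these conditions fail, the embeddings with an elliptic point form an open dense subset of the isotopy class of $f_0$ in the $\mathcal C^\infty$ topology.
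\end{theorem}

\begin{corollary}\label{cor:euclid}
A closed orientable $n$-dimensional submanifold $M\subset\C^n$, $n\ge3$, is isotopic to one with only hyperbolic CR-singular points if and only if $TM\otimes\C$ is trivial. This holds for every sphere, and for a connected orientable four-manifold it holds exactly when the signature is zero.
\end{corollary}

Thus every embedding of $\CP^2$ into $\C^4$ is isotopic to one with a basis of Stein tubular neighbourhoods, although such embeddings form a nowhere dense set. In particular, nongeneric singularities cannot be avoided in Theorem~\ref{thm:stein}.

Our starting point is the scheme of \cite{SS}: prescribe a model along the intended singular locus, extend its differential formally, and apply Gromov's $h$-principle on the complement. Here the singular locus is an immersed submanifold of codimension two with weights. The main new step is to show, using Segal's theorem on the stable homotopy of $\CP^\infty$ \cite{Segal}, that such loci account for every class in reduced $K$-theory.

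All manifolds and maps are smooth. We may assume that $M$ is connected and $m\ge2$, and we fix a Hermitian metric on $X$. We write $\CT M=TM\otimes\C$ and denote by $d_\C f:\CT M\to f^*TX$ the complex-linear extension of $df$. A real bundle map into $f^*TX$ is a \emph{totally real monomorphism} if its complex-linear extension is injective on every fibre.

\section{A normal crossings model}\label{sec:model}

A \emph{divisor} in $M$ is a self-transverse immersion $\iota:S\to M$ of a closed $(m-2)$-manifold, together with an orientation of its normal bundle and a locally constant \emph{weight} $d:S\to\{2,3,\dots\}$. The manifold $S$ may be empty or disconnected. We regard the normal bundle as a complex line bundle $L\to S$. Put $\Sigma=\iota(S)$, and let $\Sigma_k$ be the closed set of points with at least $k$ preimages. Then $\Sigma_k\setminus\Sigma_{k+1}$ is a submanifold of codimension $2k$.

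We use charts $(x,z)$ on $M$ with values in $\R^{m-2k}\times\C^k$, where $k$ depends on the chart, in which the branches of $\Sigma$ are the sets $\{z_j=0\}$, cooriented by $\bar z_j$. The weight of the $j$-th branch is denoted by $d_j$. Given a point $p$ of such a chart, the \emph{reduced chart at $p$} is obtained by counting $\Real z_j$ and $\Imag z_j$ among the $x$-coordinates whenever $z_j(p)\ne0$. A finite family of charts is \emph{compatible} if, for every $p\in\Sigma$, any two reduced charts at $p$ are related near $p$, after reordering the branches, by
\begin{equation}\label{eq:transition}
 x'=\phi(x),\qquad z_j'=u_j(x)z_j,\qquad u_j(x)\in\C\setminus\{0\}.
\end{equation}
If \eqref{eq:transition} holds near $p$, the reduced charts at all nearby points are related in the same way.

\begin{lemma}\label{lem:atlas}
For every divisor, $\Sigma$ is covered by a compatible family of charts.
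\end{lemma}

\begin{proof}
We use downward induction on $k$. Suppose that a compatible family covers $\Sigma_{k+1}$, and let $O$ be the union of its domains. Shrink each domain to a relatively compact subset so that the new union $O'\Subset O$ still contains $\Sigma_{k+1}$.

Put $Y=\Sigma_k\setminus\Sigma_{k+1}$. Its normal bundle $N$ is locally the sum of the normal bundles $N_1,\dots,N_k$ of the branches, and the summands are globally defined up to order. By \eqref{eq:transition}, the reduced charts determine the following data along $Y\cap O$: complex structures on the $N_j$ for which $dz_j$ is complex linear, the germ of a retraction $\pi(x,z)=(x,0)$ onto $Y$, and the germ of a section $s=(z_1,\dots,z_k)$ of $\pi^*N$. The $j$-th component of $s$ vanishes on the $j$-th branch, and the derivative of $s$ along $Y$ is the projection $TM|_Y\to N$.

Extend the complex structures and the retraction along all of $Y$, without changing them near $Y\cap\overline{O'}$. The two stated properties of $s$ can be satisfied locally and are preserved by convex combinations, so $s$ extends in the same way. The map $(\pi,s)$ identifies a neighbourhood of $Y$ with a neighbourhood of the zero section in $N$. Coordinates on $Y$ and frames of the $N_j$ now give a compatible family covering the compact set $Y\setminus O'$. Restrict these charts to a sufficiently small neighbourhood of that set. They then meet $O'$ only near the compact set $Y\cap\partial O'$, where $(\pi,s)$ was not changed. Hence they are compatible with the shrunken old charts.
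\end{proof}

From now on, each divisor is equipped with such a family. The forms
\[
 dx_i,\qquad dz_j,\qquad d\bigl(\bar z_j^{\,d_j}\bigr)
\]
are a basis of the complex cotangent space outside $\Sigma$, so they freely generate a sheaf of modules over the smooth functions. By \eqref{eq:transition}, this sheaf does not depend on the chart. Together with the sheaf of all complex one-forms on $M\setminus\Sigma$, it is therefore the sheaf of sections of the dual of a complex vector bundle $E\to M$ of rank $m$. Denote the dual local frame of $E$ by $(\partial_x,\partial_z,\partial_w)$. Evaluation of forms on vectors gives a bundle map $\delta:\CT M\to E$. In the frames $(\partial_x,\partial_z,\partial_{\bar z})$ and $(\partial_x,\partial_z,\partial_w)$,
\begin{equation}\label{eq:delta}
 \delta=\diag\bigl(1,\dots,1,\ d_1\bar z_1^{\,d_1-1},\dots,d_k\bar z_k^{\,d_k-1}\bigr).
\end{equation}
Outside $\Sigma$, we use $\delta$ to identify $E$ with $\CT M$. The restriction of $\delta$ to the real tangent bundle $TM$ is injective everywhere, since $dx$ and $dz$ are among its components.

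A map $f$ from an open subset of $M$ to $X$ is \emph{admissible} if, near each point of $\Sigma$ in its domain, it can be written in a reduced chart as
\begin{equation}\label{eq:admissible}
 f(x,z)=F\bigl(x,z,\bar z_1^{\,d_1},\dots,\bar z_k^{\,d_k}\bigr),
\end{equation}
where $F(x,z,w)$ is smooth and is holomorphic in $(z,w)$. By \eqref{eq:transition}, this condition is independent of the chart. If it holds at a point, it holds at all nearby points. The germ of $F$ is determined by $f$, as one sees from the Taylor series in $z$ and $\bar z$. For an admissible map there is a unique smooth complex bundle map $Df:E\to f^*TX$ with
\[
 d_\C f=Df\circ\delta.
\]
Its columns in the above frame are the derivatives $F_x,F_z,F_w$.

\begin{lemma}\label{lem:monomial}
Let $f:M\hookrightarrow X$ be an admissible embedding such that $Df$ is injective on every fibre. Then $f$ is monomial, and its exponents at a point are the weights of the branches of $\Sigma$ through that point.
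\end{lemma}

\begin{proof}
Write $f$ as in \eqref{eq:admissible}, using a reduced chart centred at the given point and a holomorphic chart on $X$. Outside $\Sigma$ we take $k=0$. Choose a complex-linear map $R:\C^{n-m}\to\C^n$ whose image is complementary to that of $Df$ at the origin. By Borel's lemma, $F(x,z,w)+Rt$ has a smooth extension $\widehat F(x+iy,z,w,t)$ whose Taylor series in $y$ is
\[
 \sum_\alpha\frac{(iy)^\alpha}{\alpha!}\,\partial_x^\alpha F(x,z,w)+Rt.
\]
The coefficients are holomorphic in $(z,w,t)$, so $\bar\partial\widehat F$ vanishes to infinite order on $\{y=0\}$. The differential of $\widehat F$ at the origin is invertible, and $\widehat F$ maps the germ of \eqref{eq:model} onto the germ of $f(M)$. Its local inverse gives the required coordinates.
\end{proof}

\section{The $K$-theory class of a divisor}\label{sec:K}

We represent classes in compactly supported $K$-theory by bounded complexes of vector bundles which are exact outside a compact set \cite{ABS}, \cite[\S3]{SegalK}. The class of a complex is homotopy invariant and is unchanged on passing to a subcomplex with exact quotient, or to the quotient by an exact subcomplex. It depends only on the restriction of the complex to a neighbourhood of its support, the set where it is not exact.

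The Thom class of a line bundle $\pi:L\to S$ is the complex $\nu:\C\to\pi^*L$, where $\nu$ is the tautological section. We choose signs so that it restricts to $[L]-1$ on $S$. The Bott class of $\C^a=\R^{2a}$ is given by Clifford multiplication
\[
 \beta(\tau)=\sum_{i=1}^{2a}\tau_i\beta_i:W_0\longrightarrow W_1,
\]
which is real linear in $\tau$ and invertible for $\tau\ne0$.

Let $S$ be a closed $(m-2)$-manifold with a complex line bundle $L$, and let $\iota:S\to M$ be a map together with a stable isomorphism $TS\oplus L\cong\iota^*TM$ of real bundles. For large $a$, choose an embedding $e:S\to\C^a$. The normal bundle of $\widehat S=(\iota,e)(S)$ in $M\times\C^a$ is identified with $L\oplus\C^a$. The \emph{Gysin map}
\[
 \iota_!:K(S)\longrightarrow K(M)
\]
is the Thom isomorphism for this bundle, followed by extension to $M\times\C^a$ and the inverse of the Bott isomorphism. It depends only on the homotopy class of the data and is additive under disjoint unions. It changes sign if the stable isomorphism is composed with a reflection of a trivial summand.

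\begin{lemma}\label{lem:class}
For every divisor,
\[
 [E]-[\CT M]=\iota_!\bigl([L]+[L^2]+\dots+[L^{d-1}]\bigr).
\]
\end{lemma}

\begin{proof}
Let $V$ denote the complex $\delta:\CT M\to E$. Suppose that $q\in S$ corresponds to the branch $\{z_j=0\}$ in a reduced chart at $\iota(q)$. By \eqref{eq:transition}, the following germs at $\iota(q)$ do not depend on the chart: the map $\pi^q:(M,\iota(q))\to(S,q)$ obtained by setting $z_j=0$, and the subcomplex
\[
 \ell^q=\bigl(\C\partial_{\bar z_j}\longrightarrow\C\partial_{w_j}\bigr)\subset V.
\]
Using $\bar z_j$ as a fibre coordinate, we identify $\pi^q$ with the germ of $\pi:L\to S$. A change of chart gives $\partial_{\bar z_j}=\bar u_j\partial_{\bar z_j'}$ and $\partial_{w_j}=\bar u_j^{\,d}\partial_{w_j'}$. Hence $\ell^q$ is canonically the complex
\begin{equation}\label{eq:line}
 d\cdot\nu^{d-1}:\pi^*L\longrightarrow\pi^*L^d.
\end{equation}
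By \eqref{eq:delta}, the fibre $V_p$ at any $p\in M$ contains $\bigoplus_{\iota(q)=p}\ell^q_p$ with exact quotient.

Let $e_1,\dots,e_{2a}$ be the real components of $e$. There are chain maps $T_i:V\to V$ which act on each germ $\ell^q$ as multiplication by $e_i\circ\pi^q$. Indeed, in a reduced chart we can use diagonal matrices, and away from $\Sigma$ we can use zero. A partition of unity combines these local choices. For $s\in[0,1]$, let $\mathcal K_s$ be the complex on $M\times\C^a$ given by the mapping cone of
\[
 \sum_{i=1}^{2a}(\tau_i-sT_i)\otimes\beta_i:V\otimes W_0\longrightarrow V\otimes W_1.
\]
Its fibre at $(p,\tau)$ contains the subcomplex
\[
 \bigoplus_{\iota(q)=p}\ell^q_p\otimes\beta\bigl(\tau-se(q)\bigr).
\]
The quotient is the cone of a map between exact complexes, and is therefore exact. Thus $\mathcal K_s$ is supported on the compact set $(\iota,se)(S)$, and $\mathcal K_0$ and $\mathcal K_1$ define the same class.

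The complex $\mathcal K_0$ is the product of $V$ with the Bott class. The complex $\mathcal K_1$ is supported on $\widehat S$. Near $(\iota(q),e(q))$ it has the subcomplex $\ell^q\otimes\beta(\tau-e\circ\pi^q)$. Since $e$ is injective, the quotient is exact at this point, and hence nearby. These germs fit together along $\widehat S$. Use $\tau-e\circ\pi^q$ as the second fibre coordinate to identify a neighbourhood of $\widehat S$ with a neighbourhood of the zero section in $L\oplus\C^a$. The class of $\mathcal K_1$ is then the product of \eqref{eq:line} with the Bott class. Up to a constant factor, \eqref{eq:line} is the composition of the maps $\nu:\pi^*L^j\to\pi^*L^{j+1}$ for $1\le j<d$. Its class is the sum of their classes, which is $[L]+\dots+[L^{d-1}]$ times the Thom class of $L$.
\end{proof}

We use Segal's theorem \cite{Segal} in the following form. The inclusion $\CP^\infty\to BU$ extends, by Bott periodicity, to an infinite loop map $\Omega^\infty\Sigma^\infty\CP^\infty\to BU$, and this map has a right homotopy inverse. Consequently, for every $\kappa\in K(M)$ of virtual rank zero there are integers $a,N$ and a pointed map
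\begin{equation}\label{eq:segal}
 g:(M\times\C^a)^+\longrightarrow\CP^N\wedge(\C^a)^+,
 \qquad g^*\bigl(([\cO(1)]-1)\cdot\beta\bigr)=\kappa\cdot\beta,
\end{equation}
where ${}^+$ denotes one-point compactification.

\begin{proposition}\label{prop:divisor}
Every class $\kappa\in K(M)$ of virtual rank zero equals $[E]-[\CT M]$ for a divisor with weights at most $\lfloor m/2\rfloor+1$.
\end{proposition}

\begin{proof}
The space $\CP^N$ is the Thom space of $\cO(1)\to\CP^{N-1}$, with Thom class $[\cO(1)]-1$. Make the map \eqref{eq:segal} transverse to $\CP^{N-1}\times\{0\}$. The preimage is a closed $(m-2)$-manifold $S\subset M\times\C^a$ with normal bundle $L\oplus\C^a$, where $L$ is the pullback of $\cO(1)$. Its projection $\iota:S\to M$ satisfies $\iota_!(1)=\kappa$.

Put $\mu=\lfloor m/2\rfloor$. Since $\dim S<2\mu$, the bundle $L$ is induced from $\CP^{\mu-1}$, so $(1-[L])^\mu=0$. Expanding and regrouping gives
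\begin{equation}\label{eq:unit}
 1=\sum_{d=2}^{\mu+1}(-1)^d\binom{\mu+1}{d}\bigl([L]+\dots+[L^{d-1}]\bigr)\qquad\text{in }K(S).
\end{equation}
For each $d=2,\dots,\mu+1$, take $\binom{\mu+1}{d}$ copies of $(S,L,\iota)$ and give them weight $d$. When $d$ is odd, compose their stable isomorphisms with a reflection. By \eqref{eq:unit}, the disjoint union $(S',L',\iota')$ satisfies
\begin{equation}\label{eq:push}
 \iota'_!\bigl([L']+\dots+[(L')^{d-1}]\bigr)=\kappa.
\end{equation}

The space $\mathrm O/\mathrm O(m)$ is $(m-1)$-connected and $\dim S'=m-2$. The stable isomorphism is therefore homotopic to the stabilization of an isomorphism $TS'\oplus L'\cong\iota'^*TM$. By Hirsch's immersion theorem \cite{HirschImm}, the resulting monomorphism $TS'\to TM$ is homotopic to the differential of an immersion. This homotopy identifies the normal bundle with $L'$ and preserves the Gysin map. A small perturbation makes the immersion self-transverse. The proposition follows from \eqref{eq:push} and Lemma~\ref{lem:class}.
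\end{proof}

\section{The formal differential and the top obstruction}\label{sec:formal}

Fix a divisor. A \emph{formal solution} is a pair $(f,B)$, where $f:M\hookrightarrow X$ is an embedding and $B:E\to f^*TX$ is a complex bundle monomorphism, such that
\[
 A=B\circ\delta|_{TM}
\]
is homotopic to $df$ through real monomorphisms $TM\to f^*TX$. The last condition is preserved under homotopies of the pair.

Real monomorphisms $TM\to f^*TX$ are sections of a bundle whose fibre retracts onto the Stiefel manifold $V_{2n,m}$, which is $(2n-m-1)$-connected. If $m<n$, any two sections are homotopic, and the same holds relatively. If $m=n$, the only obstruction to a homotopy between two sections is their difference class
\[
 \ob(A_0,A_1)\in H^n(M;\Pi),
\]
where $\Pi$ is a local system with fibre $\pi_n(V_{2n,n})$. It satisfies $\ob(A_0,A_2)=\ob(A_0,A_1)+\ob(A_1,A_2)$; see \cite[Part~III]{Steenrod}. We cancel this class by inserting a component of the kind used in \cite[\S2]{SS}. The function $h$ below is taken from there.

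\begin{proposition}\label{prop:formal}
Let $n\ge3$, let $f:M\hookrightarrow X$ be an embedding, and suppose that a divisor satisfies
\begin{equation}\label{eq:K-condition}
 [f^*TX]=[E]+(n-m)\qquad\text{in }K(M).
\end{equation}
After adding to the divisor, if necessary, an embedded submanifold of weight two disjoint from $\Sigma$, there is a formal solution $(f,B)$.
\end{proposition}

\begin{proof}
Stably isomorphic complex bundles of rank $n\ge m/2$ over $M$ are isomorphic. Hence $f^*TX\cong E\oplus\C^{n-m}$, which gives a monomorphism $B$. If $m<n$, we are done.

Assume that $m=n$. Choose an open coordinate ball $O$ whose closure misses $\Sigma$, and identify it with $\R^{n-1}\times\R$, with coordinates $(y,v)$. Since $M$ is connected, Poincar\'e duality shows that the map
\[
 \pi_n(V_{2n,n})\cong H^n_c(O;\Pi)\longrightarrow H^n(M;\Pi)
\]
is onto. The monomorphisms $\R^n\to\C^n$ which are standard on $\R^{n-1}$ form the space $\C^n\setminus\R^{n-1}\simeq S^n$. This sphere is the fibre of $V_{2n,n}\to V_{2n,n-1}$, and it generates $\pi_n(V_{2n,n})$ because the base is $n$-connected. Let $\omega\in H^n(M;\Pi)$ be its image. It suffices to change $\ob(df,A)$ by an arbitrary multiple of $\omega$.

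Let $G\subset\R^{n-1}$ be a compact smoothly bounded domain, not necessarily connected. Let $r(y)$ be a defining function of $G$, negative in the interior and equal to the signed distance near $\partial G$. Add $\Gamma=\partial G\times\{0\}$ to the divisor with weight two. Along $\Gamma$, use the charts $(x,z)$ in which $z=r+iv$ and $x$ gives the nearest point of $\partial G$ in local coordinates. Denote the new bundle map by $\delta':\CT M\to E'$.

Choose a compactly supported function $\eta:O\to[0,1]$ equal to one near $G\times\{0\}$, and a vector field $\xi$ on $\R^{n-1}$ which equals $\nabla r$ near $\partial G$ and has nondegenerate zeros in $G$. Put
\[
 h=1-\eta+\eta\,(r-iv),\qquad Z=\partial_v-i\xi .
\]
Then $h^{-1}((-\infty,0])=G\times\{0\}$ and $h^{-1}(0)=\Gamma$. Near $\Gamma$ we have $h=\bar z$ and $Z=-2i\partial_{\bar z}$. Let $P$ be the endomorphism of $\CT O$ defined by
\[
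 P\partial_{y_j}=\partial_{y_j},\qquad PZ=hZ.
\]
It has determinant $h$ and is the identity outside a compact set. Near $\Gamma$ we have $P\partial_{\bar z}=\bar z\partial_{\bar z}$ and $\delta'\partial_{\bar z}=2\bar z\partial_w$. Hence $P=P'\circ\delta'$ for a smooth map $P':E'|_O\to\CT O$. Its determinant near $\Gamma$, in the frames of \eqref{eq:delta}, is $1/2$, so $P'$ is an isomorphism on all of $O$. Define $B'=B\circ P'$ on $O$ and $B'=B$ elsewhere, and put $A'=B'\circ\delta'|_{TM}$.

Trivialize $f^*TX|_O$ by $B$. Then $A$ is the standard inclusion $\R^n\to\C^n$, while $A'$ agrees with it on $\R^{n-1}$ and
\[
 A'\partial_v=h\,\partial_v+i(1-h)\xi.
\]
Modulo $\R^{n-1}$, this vector is
\[
 \bigl(h,\ (1-\Real h)\xi\bigr)\in(\C\times\R^{n-1})\setminus\{0\}\simeq S^n.
\]
This map is constant outside a compact subset of $O$. The preimage of the ray $(-\infty,0)\times\{0\}$ consists of the points $(y,0)$ with $y\in G$ and $\xi(y)=0$. Near such a point, the components transverse to the ray are $(-v,(1-r)\xi)$. The local degree is therefore the index of $\xi$, up to a sign depending only on orientation conventions. By the Poincar\'e--Hopf theorem,
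\begin{equation}\label{eq:euler}
 \ob(A,A')=\pm\chi(G)\,\omega,
\end{equation}
with a sign independent of $G$. Every integer is the Euler characteristic of a compact planar domain. Taking products with a ball and rounding corners gives the same conclusion in $\R^{n-1}$ for all $n\ge3$. We can thus choose $G$ so that $\ob(df,A')=0$.
\end{proof}

\begin{remark}
This is the only place where the assumption $n\ge3$ is used. For $n=2$, the domain $G$ is a union of intervals, so \eqref{eq:euler} changes the obstruction in one direction only. For the four-sphere in \cite{SS}, $G$ is a handlebody of genus two and $\chi(G)=-1$.
\end{remark}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:hyperbolic}}\label{sec:proofs}

We need Gromov's $h$-principles for totally real immersions and embeddings \cite[\S2.4.5]{Gromov}, \cite[\S\S19.3--19.4]{EM}. Let $W$ be a compact manifold of dimension at most $n$, and let $C\subset W$ be a closed set containing $\partial W$.

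\begin{enumerate}
\item[(i)] Let $f:W\to\C^n$ be a map and $A:TW\to W\times\C^n$ a totally real monomorphism with $A=df$ near $C$. Then $f$ can be uniformly approximated by totally real immersions $g$, equal to $f$ near $C$, for which $dg$ and $A$ are joined by a path of totally real monomorphisms fixed near $C$.
\item[(ii)] Let $f:W\hookrightarrow X$ be an embedding. Suppose that a path of real monomorphisms $TW\to f^*TX$, fixed near $C$, joins $df$ to a totally real monomorphism. Then there is an arbitrarily $\mathcal C^0$-small isotopy, fixed on $C$, from $f$ to a totally real embedding.
\end{enumerate}

A formal solution $(f,B)$ is \emph{holonomic near} a subset of $M$ if, on some neighbourhood of that subset, $f$ is admissible and $B=Df$. We first achieve this along $\Sigma$, one simplex at a time.

\begin{lemma}\label{lem:simplex}
Let $(f,B)$ be a formal solution which is holonomic near a closed set $C\subset\Sigma$. Let $\sigma\subset\Sigma_k\setminus\Sigma_{k+1}$, $k\ge1$, be a smoothly embedded closed simplex contained in a chart of the divisor, with $\sigma\cap C=\partial\sigma$. Let $U$ be an open subset of a holomorphic chart of $X$ such that
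\[
 U\cap f(C\cup\sigma)=f(\Int\sigma).
\]
There is a homotopy $(\varphi_s\circ f,B_s)$ from $(f,B)$ to a formal solution which is holonomic near $C\cup\sigma$. Here $\varphi_s$ is an isotopy of $X$ with compact support in $U$, and $B_s=B$ outside a compact subset of $f^{-1}(U)$.
\end{lemma}

\begin{proof}
We regard $U$ as a subset of $\C^n$. All changes take place away from a neighbourhood of $\partial\sigma$. Put $j=\dim\sigma\le m-2$. The reduced chart is the same at all points of $\sigma$. After a change of the $x$-coordinates near $\sigma$, we may write $x=(x',x'')$, with $x'\in\R^j$ and $\sigma\subset\{x''=0,\ z=0\}$. Put $\eta=(x'',z,w)$, and write $B=(B_1,B_2)$, where the columns of $B_1$ correspond to $x'$ and those of $B_2$ to $\eta$.

We first construct an admissible germ along $\sigma$. The matrix $B_1$ defines a totally real monomorphism on $T\sigma$, equal to $d(f|_\sigma)$ near $\partial\sigma$. Apply (i) relative to a closed collar of $\partial\sigma$. We obtain a totally real immersion $g$ of $\sigma$, equal to $f$ on the collar, and so close to $f$ that the linear homotopy between them maps $\Int\sigma$ into $U$. Since $j<n$, general position makes $g$ an embedding. Forgetting the last columns of an injective complex matrix is a fibration. Hence the homotopy given by (i) lifts to a homotopy of complex monomorphisms, fixed near $\partial\sigma$, from $B|_\sigma$ to a matrix $(\partial g/\partial x',\,R(x'))$. Set
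\[
 F_0(x',\eta)=g(x')+R(x')\eta.
\]
Near $\partial\sigma$, the map $f$ has the form \eqref{eq:admissible}, and $F-F_0=O(|\eta|^2)$ because $B=Df$ there. Let $\theta(x')$ be a cutoff function supported in this region and equal to one near $\partial\sigma$. The map $F_0+\theta(F-F_0)$ is holomorphic in $(z,w)$. Substituting $w_i=\bar z_i^{\,d_i}$ gives an admissible map $\widetilde f$ on a neighbourhood of $\sigma$, with
\[
 \widetilde f=f\ \text{ near }\partial\sigma,\qquad
 \widetilde f|_\sigma=g,\qquad
 D\widetilde f|_\sigma=(\partial g/\partial x',\,R).
\]
Since $\delta|_{TM}$ is injective, $\widetilde f$ is an embedding near $\sigma$.

Next we move $f$ to $\widetilde f$ near $\sigma$. Since $2j+1<2n$, the linear homotopy from $f|_{\Int\sigma}$ to $g|_{\Int\sigma}$ can be perturbed to a compactly supported isotopy of proper embeddings into $U$. It extends to a compactly supported isotopy of $U$ \cite[Chapter~8]{Hirsch}. After this isotopy, $f$ and $\widetilde f$ agree on $\sigma$ and near $\partial\sigma$. Their normal derivatives give two $(m-j)$-frames in the normal bundle of $g(\sigma)$, which has rank $2n-j$. The frames are homotopic relative to a neighbourhood of $\partial\sigma$, because
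\[
 \pi_j(V_{2n-j,\,m-j})=0\qquad\text{for }j<2n-m.
\]
Cover this homotopy by automorphisms of the normal bundle which are the identity near $\partial\sigma$, and realize them by an isotopy in a tubular neighbourhood, fixing $g(\sigma)$. The normal derivatives now agree. The linear homotopy from $f$ to $\widetilde f$ therefore consists of embeddings on a small neighbourhood of $\sigma$, and it is constant near $\partial\sigma$. Apply isotopy extension once more. Altogether we obtain an isotopy $\varphi_s$ with compact support in $U$ such that $\varphi_1\circ f=\widetilde f$ near $\sigma$, where $f$ again denotes the original embedding.

During this isotopy, keep $B$ constant as a map $E|_{f^{-1}(U)}\to\C^n$. At the end, extend the homotopy from $B|_\sigma$ to $D\widetilde f|_\sigma$ to a homotopy of $B$ with compact support in $f^{-1}(U)$. A linear interpolation in a small neighbourhood then gives $B=D\widetilde f$ near $\sigma$. Nothing has changed near $C$.
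\end{proof}

\begin{proposition}\label{prop:realization}
If $(f_0,B)$ is a formal solution, then $f_0$ admits an arbitrarily $\mathcal C^0$-small isotopy to an admissible embedding $f$ with $Df$ injective on every fibre.
\end{proposition}

\begin{proof}
We make the formal solution holonomic near $\Sigma_k$ by downward induction on $k\ge1$. Suppose that $(f,B)$ is holonomic near $\Sigma_{k+1}$. Choose a compact smooth domain $Y\subset\Sigma_k\setminus\Sigma_{k+1}$ such that $(f,B)$ is holonomic near $C_0=\Sigma_k\setminus\Int Y$. Given $\varepsilon>0$, triangulate $Y$ so that each simplex lies in a chart of the divisor and has image of diameter less than $\varepsilon$.

For $j=0,\dots,m-2k$ in turn, apply Lemma~\ref{lem:simplex} simultaneously to all $j$-simplices not contained in $\partial Y$. Take $C$ to be the union of $C_0$ and the $(j-1)$-skeleton, and take the sets $U$ pairwise disjoint. If the images of all simplices have diameter less than $3^j\varepsilon$ before this step, the sets $U$ can also be chosen of diameter less than $3^j\varepsilon$. Every point then moves by less than $3^j\varepsilon$, and the new images have diameter less than $3^{j+1}\varepsilon$. For small $\varepsilon$, all the sets $U$ therefore lie in holomorphic charts, and the total isotopy is as small as we wish. This completes the induction.

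We now have a formal solution $(f,B)$ which is holonomic near $\Sigma$. The monomorphism $A=B\circ\delta|_{TM}$ equals $df$ near $\Sigma$ and is totally real on $M\setminus\Sigma$. We claim that $df$ and $A$ are homotopic relative to a neighbourhood of $\Sigma$. For $m<n$ there is no obstruction. For $m=n$, the obstruction lies in the middle group of the exact sequence
\[
 H^{n-1}(\Sigma;\Pi)\longrightarrow H^n_c(M\setminus\Sigma;\Pi)\longrightarrow H^n(M;\Pi)
\]
and maps to $\ob(df,A)=0$. The first group vanishes because $\dim\Sigma\le n-2$, which proves the claim.

Choose compact smoothly bounded neighbourhoods $N_0\subset\Int N_1$ of $\Sigma$ such that the homotopy is constant near $N_1$. Apply (ii) with $W=M\setminus\Int N_0$ and $C=N_1\cap W$. If the isotopy is small enough, the image of $M\setminus\Int N_1$ never meets $f(N_0)$. It therefore extends to an isotopy of $M$ which is fixed on $N_1$. The final embedding is unchanged near $\Sigma$ and is totally real on $M\setminus\Sigma$, as required.
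\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:divisor} to
\[
 \kappa=[f_0^*TX]-[\CT M]-(n-m).
\]
The resulting divisor satisfies \eqref{eq:K-condition}. Proposition~\ref{prop:formal} gives a formal solution, and all weights remain at most $\lfloor m/2\rfloor+1$. The theorem follows from Proposition~\ref{prop:realization} and Lemma~\ref{lem:monomial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
Assume (a). Let $\Sigma$ be the zero set of a section of $\Lambda$ transverse to zero, and give it weight two. Then $L=\Lambda|_\Sigma$ and $\iota_!(1)=[\Lambda]-1$, so Lemma~\ref{lem:class} gives
\[
 [E]-[\CT M]=\iota_!\iota^*[\Lambda]=[\Lambda^2]-[\Lambda].
\]
Thus \eqref{eq:K-condition} holds. The divisor produced by Proposition~\ref{prop:formal} is still embedded and of weight two. Proposition~\ref{prop:realization} and Lemma~\ref{lem:monomial} give a monomial embedding with $k=1$ and $d_1=2$ at every CR-singular point. These points have $b=0$ and $c=1$ in \eqref{eq:bishop}, which proves (b). Clearly (b) implies (c).

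Let $f$ be an immersion as in (c). Condition (a) depends only on the homotopy class, so we may check it for $f$. The section $\Delta=\det d_\C f$ of $\Lambda$ vanishes exactly on the CR-singular locus $\Sigma$. In the coordinates \eqref{eq:bishop}, its derivative restricted to $H_p=\{x=0\}$ is
\[
 z\longmapsto bz+2c\bar z.
\]
At a hyperbolic point this is an orientation-reversing isomorphism $H_p\to\Lambda_p$. Hence $\Sigma$ is a closed submanifold of codimension two, and $\Lambda|_\Sigma$ is isomorphic to the conjugate line bundle $\overline H$. The kernel of $d_\C f$ along $\Sigma$ is spanned by $\partial_{\bar z}$, so it is also isomorphic to $\overline H$.

On a thin tube around $\Sigma$, choose a subbundle $V\subset\CT M$ of corank one on which $d_\C f$ is injective, and put $\ell=\CT M/V$. The quotient of the complex $d_\C f$ by its exact subcomplex $V\to d_\C f(V)$ is $\Delta:\ell\to\ell\otimes\Lambda$. Since $\ell|_\Sigma\cong\overline H\cong\Lambda|_\Sigma$, we have $\ell\cong\Lambda$ on the tube. Both $d_\C f$ and $\Delta:\Lambda\to\Lambda^2$ are isomorphisms outside $\Sigma$, so they define the same class in $K(M)$. This is (a).

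Finally, suppose that these conditions fail. The derivative of $\Delta$ is also onto at an elliptic point, so having an elliptic point is an open condition. Every embedding isotopic to $f_0$ has a CR-singular point which is not hyperbolic. Let $k$ be its order, and write the image near this point as a graph
\[
 y=O(2),\qquad w=O(2),\qquad (x+iy,z,w)\in\C^{n-2k}\times\C^k\times\C^k.
\]
If $k\ge2$, a linear change of $w$ makes the coefficient of $\bar z_1^2$ in $w_1$ vanish. Add $\varepsilon\bar z_j$, multiplied by a cutoff function, to $w_j$ for each $j\ge2$. The origin becomes a point of order one, with complex tangent line the $z_1$-axis and with $c=0$. For every $k$, we thus have an arbitrarily close embedding with a point of order one at which $|b|\ge2|c|$. Adding a suitable small multiple of $|z_1|^2$ to $w_1$ near the origin makes this point elliptic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:euclid}]
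Here $\Lambda$ is trivial, so (a) says that $\CT M$ is stably trivial, which in this rank is equivalent to being trivial. Spheres are stably parallelizable. On a closed connected oriented four-manifold, $\CT M$ has trivial determinant and is classified by $c_2(\CT M)=-p_1(M)$. The Pontryagin number is three times the signature.
\end{proof}

\section{Stein neighbourhoods}\label{sec:stein}

The models \eqref{eq:model} are cut out transversally by pluriharmonic functions, whose sum of squares is plurisubharmonic. For the surface $w=\bar z^2$, this is the function used in \cite{F03}; in \cite[\S5]{SS} it is multiplied by $1+|z|^2$. We use a large weight of the latter kind to absorb the errors that arise from patching along the singular locus.

\begin{proposition}\label{prop:psh}
Let $M\subset X$ be the image of a monomial embedding. On some neighbourhood of $M$ there is a smooth plurisubharmonic function $\rho\ge0$ with $\rho^{-1}(0)=M$, which is strictly plurisubharmonic outside the CR-singular locus and has positive definite real Hessian in the normal directions along $M$. There is also a strictly plurisubharmonic function on a neighbourhood of $M$.
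\end{proposition}

\begin{proof}
We identify $TX$ with $T^{1,0}X$ and write $\Levi_g(v)$ for the Levi form of a function $g$. In a chart as in \eqref{eq:model}, consider the submersion
\[
 u=\bigl(\Imag\zeta,\ \Real(w_j-z_j^{d_j}),\ \Imag(w_j+z_j^{d_j}),\ \Real t,\ \Imag t\bigr)
\]
to $\R^{2n-m}$, where $j=1,\dots,k$. Its zero set is $M$. Every component is the real part of a holomorphic polynomial in the coordinates, so its Levi form vanishes to infinite order along $M$. Choose a cutoff function $\theta\ge0$ with compact support in the chart, which is a product of functions of the individual complex coordinates, each equal to one near zero. Take finitely many such charts, indexed by $\alpha$, so that the sets $\{\theta_\alpha>0\}$ cover $M$. Define
\[
 \rho_0=\sum_\alpha\theta_\alpha^2|u^\alpha|^2,\qquad
 \phi=\sum_\alpha\theta_\alpha|z^\alpha|^2,\qquad
 Q(v)=\sum_\alpha\theta_\alpha^2|\partial u^\alpha(v)|^2.
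\]
Near $M$, the function $\rho_0$ is comparable to $\dist(\cdot,M)^2$. At a point $p\in M$, the form $Q$ vanishes exactly on $H_p$.

For a single component $u$ of $u^\alpha$, with $\theta=\theta_\alpha$, we have
\[
 \Levi_{\theta^2u^2}=2\theta^2|\partial u|^2+2\theta^2u\,\Levi_u
 +8\theta u\Real\bigl(\partial\theta\,\overline{\partial u}\bigr)+u^2\Levi_{\theta^2}.
\]
The third term is at least $-\theta^2|\partial u|^2-16u^2|\partial\theta|^2$. Summing over all components and charts, we obtain for unit vectors $v$ near $M$
\begin{equation}\label{eq:rho0}
 \Levi_{\rho_0}(v)\ge Q(v)-C\rho_0,\qquad
 |\partial\rho_0(v)|\le C\Bigl(\sqrt{\rho_0Q(v)}+\rho_0\Bigr).
\end{equation}

At a point $p\in M$, Levi forms may be computed in any of our charts as if the chart were holomorphic. The space $H_p$ is spanned by those $\partial_{z_j}$ for which $z_j(p)=0$, and near $p$ the function $\theta_\alpha$ does not depend on these coordinates. Consequently,
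\begin{equation}\label{eq:phi}
 \partial\phi(v)=0,\qquad
 \Levi_\phi(v)=\sum_\alpha\theta_\alpha(p)|dz^\alpha(v)|^2>0
 \qquad\text{for }0\ne v\in H_p.
\end{equation}

For $\lambda>0$, put $\rho=e^{\lambda\phi}\rho_0$. Then
\[
 e^{-\lambda\phi}\Levi_\rho=\Levi_{\rho_0}+2\lambda\Real\bigl(\partial\phi\,\overline{\partial\rho_0}\bigr)
 +\rho_0\bigl(\lambda\Levi_\phi+\lambda^2|\partial\phi|^2\bigr).
\]
By \eqref{eq:rho0} and the arithmetic--geometric mean inequality, unit vectors near $M$ satisfy
\begin{equation}\label{eq:levi}
\begin{aligned}
 e^{-\lambda\phi}\Levi_\rho(v)&\ge\tfrac12Q(v)+\rho_0\,b_\lambda(v),\\
 b_\lambda(v)&=\lambda\Levi_\phi(v)-C'-C'\lambda^2|\partial\phi(v)|^2,
\end{aligned}
\end{equation}
where $C'$ does not depend on $\lambda$. The set $\mathcal H$ of unit vectors in $\bigcup_{p\in M}H_p$ is compact. By \eqref{eq:phi}, we can fix $\lambda$ so that $b_\lambda>1$ on $\mathcal H$.

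The unit vectors over $M$ with $b_\lambda\le1$ form a compact set disjoint from $\mathcal H$, and $Q$ is positive on this set. Hence there is $c>0$ such that every unit vector based sufficiently close to $M$ satisfies $b_\lambda(v)>1$ or $Q(v)\ge c$. Shrink the neighbourhood so that $\rho_0(|b_\lambda|+1)\le c/4$. In both cases, \eqref{eq:levi} gives
\[
 e^{-\lambda\phi}\Levi_\rho(v)\ge\tfrac14Q(v)+\rho_0.
\]
The right-hand side vanishes only for $v\in\mathcal H$. Since $\rho$ is also comparable to $\dist(\cdot,M)^2$, it has all the stated properties.

On unit vectors over $M$, the form $\Levi_\phi$ is positive in a neighbourhood of $\mathcal H$, and $\Levi_\rho$ has a positive lower bound outside this neighbourhood. For small $s>0$, the function $\psi=\rho+s\phi$ is therefore strictly plurisubharmonic along $M$, and hence near $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
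Let $f$ be the monomial embedding given by Theorem~\ref{thm:main}, and identify $M$ with its image. Let $\rho$ and $\psi$ be the functions of Proposition~\ref{prop:psh}, defined on a small neighbourhood of $M$. By the Morse--Bott lemma, the sets
\[
 \Omega_\varepsilon=\{\rho<\varepsilon\},
\]
for small $\varepsilon>0$, form a basis of smoothly bounded tubular neighbourhoods of $M$. They are strongly pseudoconvex because $\rho$ is strictly plurisubharmonic outside $M$. The function $\psi+(\varepsilon-\rho)^{-1}$ is a strictly plurisubharmonic exhaustion of $\Omega_\varepsilon$, so $\Omega_\varepsilon$ is Stein.

Holomorphic and plurisubharmonic hulls agree in a Stein manifold \cite[\S\S4.3 and~5.2]{Hormander}. Hence $M=\{\rho\le0\}$ is $\cO(\Omega_\varepsilon)$-convex. The same argument, applied in a slightly larger ball, shows that the intersection of $M$ with a small closed ball in a holomorphic chart is polynomially convex.

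Finally, embed $\Omega_\varepsilon$ as a closed complex submanifold of some $\C^N$. Then $M$ is polynomially convex in $\C^N$. Let $M_k$ be the closed set of points of order at least $k$, with $M_0=M$. In a chart \eqref{eq:model} centred at a point of order $k$, the set $M_k$ is given by $\Imag\zeta=0$ and $z=w=t=0$. Thus each $M_k\setminus M_{k+1}$ is a totally real submanifold, and $M_k$ is empty for $2k>m$. On a polynomially convex compact set with a finite filtration by closed subsets whose successive differences are totally real, polynomials are dense in the continuous functions \cite[\S4]{SW}. Restricting these polynomials to $\Omega_\varepsilon$ completes the proof.
\end{proof}

\end{document}
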